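\documentclass[a4paper,11pt]{amsart}
\usepackage{geometry,amssymb,esint}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Haus}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\dv}{\operatorname{div}}
\numberwithin{equation}{section}

\title[Critical regularity for an implicit system]{The critical regularity of solutions to the implicit system $Du^TDu=g$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35F60, 34A60, 35B65, 49Q15, 53C23}
\keywords{almost everywhere solutions, equidimensional isometric maps, convex integration, fractional Sobolev spaces, selection of solutions.}

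\begin{document}

\begin{abstract}
We study the Dirichlet problem
\[
\begin{cases}
Du^TDu=g, & \text{a.e. in }\Omega,\\
u=\varphi, & \text{on }\partial\Omega,
\end{cases}
\]
where $\Omega\subset\R^n$, $u:\Omega\to\R^n$, $g$ is a smooth Riemannian metric and $\varphi$ is strictly short. We determine the best regularity that a solution can have. If $g$ is not flat, a solution with $Du\in W^{s,p}$ exists if and only if $sp<2/3$. If $g$ is flat, one exists if and only if $sp<1$. In the curved case the critical space $B^{2/3}_{1,\infty}$ is reached, and the least possible small-scale oscillation of $Du$ is governed by the integral of the cube root of the curvature. This gives a variational selection of solutions with a sharp range of validity.
\end{abstract}

\maketitle

\section{Introduction}

A first order system of implicit type asks for a Lipschitz map whose gradient lies in a prescribed set of matrices:
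\[
\begin{cases}
Du(x)\in E(x), & \text{a.e. in }\Omega,\\
u=\varphi, & \text{on }\partial\Omega.
\end{cases}
\]
Convex integration \cite{Gr,MS} and the Baire category method \cite{DM} solve such problems in great generality. They produce infinitely many solutions, but do not say how regular the best one is. Any selection principle based on regularity has to answer this question first. We answer it for the system
\begin{equation}\label{P}
\begin{cases}
Du^TDu=g, & \text{a.e. in }\Omega,\\
u=\varphi, & \text{on }\partial\Omega.
\end{cases}
\end{equation}
Here $\Omega\subset\R^n$ is a bounded connected Lipschitz domain, $n\ge2$, the map $u$ takes values in $\R^n$, and $g$ is a smooth Riemannian metric. The datum $\varphi$ is Lipschitz and \emph{strictly short}: $D\varphi^TD\varphi\le\lambda g$ a.e.\ for some $\lambda<1$. A solution folds the Riemannian domain $(\Omega,g)$ into the Euclidean space of the same dimension. That such foldings exist whatever the curvature is Gromov's equidimensional counterpart of the Nash--Kuiper theorem \cite[2.4.11]{Gr}; see also \cite{KSS}.

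We first recall what is known for $g=I$, when the system reads $Du\in O(n)$. Explicit solutions were found by Cellina and Perrotta \cite{CeP} and by Dacorogna, Marcellini and Paolini \cite{DMP1,DMP2,DMP3}. Starting from one of them, Croce and Pisante \cite{CP} proposed to select, in the plane, the solutions that minimize a weighted measure of the singularities of $Du$. Their functional involves the set $\Sigma^u_\infty$ where these singularities accumulate, which is required to have locally finite length. R\"uland, Zillinger and Zwicknagl \cite{RZZ} measured regularity on the Sobolev scale instead. For $n=2,3$ and affine data they obtained solutions with $Du\in W^{s,p}$ when $sp$ is below a positive, non-optimal constant. They noted that the explicit constructions reach every $sp<1$ in the cases they cover, and expected this to extend to $O(n)$ with arbitrary strictly short affine data.

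Curvature changes the problem. Near a point where it does not vanish, a solution can neither preserve nor reverse the orientation (see \cite{LP}), so the folds are dense there. We know of no quantitative result on how rough they must be, or how regular they can be. The analogous question in codimension one concerns $C^{1,\alpha}$ isometric immersions and is often compared with Onsager's conjecture. There, rigidity of positively curved surfaces holds for $\alpha>2/3$ \cite{CDS}, flexibility holds for $\alpha<1/(2n-1)$ \cite{In}, and the threshold is not known.

Our aim is to find the threshold in codimension zero. We prove (Theorem \ref{thm:main}) that, for $0<s<1\le p<\infty$,
\begin{equation}\label{threshold}
\begin{gathered}
\text{\eqref{P} has a solution with }Du\in W^{s,p}(\Omega)\quad\Longleftrightarrow\quad sp<\theta,\\
\theta:=\begin{cases}2/3,&\text{if $g$ is not flat in }\Omega,\\ 1,&\text{if $g$ is flat in }\Omega.\end{cases}
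\end{gathered}
\end{equation}
For a curved metric and $p=2$, the critical exponent is thus $s=1/3$. The flat case confirms the expectation of \cite{RZZ}, in every dimension and for non-affine data as well.

In the curved case we also settle the endpoint. Let $\kappa(x)$ be the largest absolute value of a sectional curvature of $g$ at $x$, and set
\[
\K:=\int_\Omega\kappa^{1/3}\,dx,\qquad
\omega(f,h):=\fint_{|z|<h}\int_{\Omega\cap(\Omega-z)}|f(x+z)-f(x)|\,dx\,dz .
\]
For all small $h$ we show that
\[
\begin{aligned}
\omega(Du,h)&\ge c\,\K\,h^{2/3}&&\text{for every solution }u&&\text{(Theorem \ref{thm:lower})},\\
\omega(Du,h)&\le C\,\K\,h^{2/3}&&\text{for some solution }u&&\text{(Theorem \ref{thm:main})},
\end{aligned}
\]
where $c$ and $C$ depend only on $n$ and on the ellipticity of $g$. The lower bound needs no boundary condition and already holds for the sign of $\det Du$. It implies that $\Sigma^u_\infty$ contains the whole curved region, so the functional of \cite{CP} has no finite analogue there. A functional that does select solutions is
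\[
\mathcal F_s(u):=\int_\Omega\int_\Omega\frac{|Du(x)-Du(y)|}{|x-y|^{n+s}}\,dx\,dy .
\]
It has a finite minimum exactly when $s<\theta$. For a curved metric this minimum is comparable to $\K/(\frac23-s)$ as $s\uparrow\frac23$ (Corollary \ref{cor:selection}).

The exponent can be guessed as follows. In a ball of radius $\ell$, distances differ from Euclidean ones by about $\kappa\ell^3$. This excess length has to be stored in pleats of thickness $h=\kappa\ell^3$ and spacing $\ell$. Such pleats fill a fraction $h/\ell=\kappa^{1/3}h^{2/3}$ of the volume.

To prove the lower bound we look for segments whose length is almost preserved, using the degree to pass from the image back to the domain. This strategy comes from the multiwell rigidity estimates of Conti and Schweizer \cite{CS} and Jerrard and Lorent \cite{JL}, where the minority phase has small perimeter. Here its perimeter is infinite in every ball. We therefore split it into a thick part, which most segments avoid, and a thin part, of which they cross very little.

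For the upper bound we solve the problem exactly for a sequence of piecewise flat metrics converging to $g$. Piecewise isometric approximation is classical in this context \cite{Br,Gr,Pe}, and interpolating between $L^1$ and $BV$ bounds along an iteration is the method of \cite{RZZ}. The optimal exponent comes from a building block which removes a metric defect of size $\delta$ exactly, changes the gradient by $O(\delta)$ in the mean, and has a complexity independent of $\delta$. It is obtained from a Voronoi diagram through Moreau's proximal map \cite{Mo}. In the plane, related patterns occur in origami tessellations \cite{LB} and in the functions with orthogonal Hessian of \cite{DMP4}.

As in \cite{CP,DM,RZZ}, the equation is understood almost everywhere. The lower bound applies in particular to Gromov's isometries, which preserve the length of every rectifiable curve. We do not claim this stronger property for the solutions we construct.

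Section \ref{sec:prelim} collects notation and known tools, and ends with the building block. Section \ref{sec:fine} studies how an isometric map acts on distances. Section \ref{sec:lower} contains the lower bound. In Section \ref{sec:dirichlet} we construct the optimal solutions and derive the selection principle.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
We write $|E|$ for the Lebesgue measure of $E$, $\chi_E$ for its characteristic function, $B_r:=B(0,r)$, and $d_U(x):=\operatorname{dist}(x,\R^n\setminus U)$. Matrices carry the operator norm, and symmetric matrices are ordered as quadratic forms. Rigid motions may reverse the orientation.

After an extension, we may assume that $g$ is smooth on $\R^n$ and that $\mu^{-1}I\le g\le\mu I$ for some $\mu\ge1$. Unless otherwise stated, $c$ and $C$ are positive constants depending only on $n$ and $\mu$. The constants in $O(\cdot)$ may depend on $g$ and $\Omega$, but are uniform with respect to the base point.

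A \emph{$g$-isometry} is a locally Lipschitz map $u$ with $Du^TDu=g$ a.e. Its \emph{orientation} is $\sigma_u:=\operatorname{sign}\det Du$. Since $Du$ is bounded and $|\det Du|\ge\mu^{-n/2}$,
\begin{equation}\label{sigmaDu}
|\sigma_u(x)-\sigma_u(y)|\le C|Du(x)-Du(y)|.
\end{equation}

For a bounded open set $U$, let $\Lip_0(U)$ be the space of Lipschitz maps $\R^n\to\R^n$ vanishing outside $U$. If $f$ is locally Lipschitz in $U$, $|Df|\le L$ and $f\to0$ at $\partial U$, then its extension by zero is $L$-Lipschitz and $|f|\le Ld_U$. We may therefore modify a Lipschitz map on countably many disjoint open sets at once, provided that boundary values are kept and gradients stay uniformly bounded. The set of solutions of \eqref{P}, that is, of $g$-isometries in $\varphi+\Lip_0(\Omega)$, is denoted by $\mathcal S$.

\subsection{Oscillation and fractional seminorms}
For $f\in L^1(\R^n)$ put
\[
\tau(f,z):=\int_{\R^n}|f(x+z)-f(x)|\,dx .
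\]
This is a seminorm in $f$, and
\begin{equation}\label{tauBV}
\tau(f,z)\le\min\big\{2\|f\|_{L^1},\ |z|\,|Df|(\R^n)\big\}.
\end{equation}
Clearly $\omega(f,h)\le\sup_{|z|<h}\tau(\chi_\Omega f,z)$. By Fubini's theorem, for every $t>0$,
\begin{equation}\label{gagliardo}
\int_\Omega\int_\Omega\frac{|f(x)-f(y)|}{|x-y|^{n+t}}\,dx\,dy=(n+t)|B_1|\int_0^\infty\omega(f,h)\,\frac{dh}{h^{1+t}} .
\end{equation}
Fix a smooth even probability density $\phi$ supported in $B_1$ and let $\phi_h(x):=h^{-n}\phi(x/h)$. For $\sigma=\sigma_u$ and $d_\Omega(x)>h$ define
\[
\sigma_h:=\sigma*\phi_h,\qquad e_h(x):=\fint_{B_h}|\sigma(x+z)-\sigma(x)|\,dz .
\]
Then
\begin{equation}\label{moll}
|\sigma_h-\sigma|+h|\nabla\sigma_h|\le Ce_h,\qquad\int_{\{d_\Omega>h\}}e_h\,dx\le\omega(\sigma,h).
\end{equation}

\subsection{Whitney decompositions}\label{subsec:whitney}
For a bounded open set $U$ and $0\le\gamma<1$ let
\[
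J_\gamma(U):=\int_Ud_U^{-\gamma}\,dx .
\]
This quantity is additive over disjoint open sets and changes by a bounded factor under bi-Lipschitz maps. It is finite for Lipschitz domains, and $J_\gamma(U\cap V)\le J_\gamma(U)+J_\gamma(V)$. If $P$ is convex and $\diam P\le r$, then $|\{x\in P:d_P(x)<t\}|\le Ctr^{n-1}$, so that
\begin{equation}\label{Jconvex}
J_\gamma(P)\le C(n,\gamma)\,r^{n-\gamma}.
\end{equation}

Let $0<\eta\le\frac12$ and $0<\ell\le\infty$. The \emph{$(\eta,\ell)$-cubes} of $U$ are the maximal open dyadic cubes $Q$ whose diameter $r_Q$ is at most $\min\{\ell,\eta d_U\}$ on $\overline Q$. They are disjoint, their closures cover $U$, and maximality gives $r_Q\ge\frac14\min\{\ell,\eta d_U\}$ on $\overline Q$. Hence
\begin{equation}\label{whitneysum}
\sum_Qr_Q^{n-\gamma}\le C\big(\ell^{-\gamma}|U|+\eta^{-\gamma}J_\gamma(U)\big).
\end{equation}
Cubes that touch have diameters in ratio at most $4$. Take $\ell=\infty$ and subdivide the minimal faces in order of increasing dimension, coning from their centres. This gives the usual \emph{Whitney triangulation} of $U$. It is locally finite and face to face, its simplices $T$ belong to finitely many similarity classes depending only on $n$, and $c\eta d_U\le\diam T\le\eta d_U$ on $T$.

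\subsection{Hausdorff content and geometric rigidity}
Let $\Haus^{n-1}_\infty(S)$ be the infimum of $\sum_ir_i^{n-1}$ over all coverings of $S$ by balls with radii $r_i$. Gustin's boxing inequality \cite{Gu} and the coarea formula give
\begin{equation}\label{boxing}
\Haus^{n-1}_\infty(\{\zeta\ge1\})\le C\int_{\R^n}|\nabla\zeta|\,dx\qquad\text{for all }\zeta\in C_c^\infty(\R^n).
\end{equation}
The next two estimates follow by fixing $y'-y$ and integrating in $y$ (see \cite[Section 2]{JL}). For $S\subset\R^n$ and $f\ge0$,
\begin{gather}
\big|\{(y,y')\in B_1\times B_1:[y,y']\cap S\ne\emptyset\}\big|\le C\,\Haus^{n-1}_\infty(S),\label{seg1}\\
\int_{B_1}\int_{B_1}\int_{[y,y']}f\,d\Haus^1\,dy\,dy'\le C\int_{B_1}f\,dy.\label{seg2}
\end{gather}
We also use the theorem of Friesecke, James and M\"uller \cite{FJM}: for every $v\in W^{1,2}(B_2;\R^n)$ there is $R\in SO(n)$ such that
\begin{equation}\label{FJM}
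\|Dv-R\|_{L^2(B_2)}\le C\,\|\operatorname{dist}(Dv,SO(n))\|_{L^2(B_2)}.
\end{equation}

\subsection{Normal coordinates}\label{subsec:normal}
For $a\in\overline\Omega$ choose a positively oriented $g(a)$-orthonormal frame $e_1,\dots,e_n$ such that the sectional curvature of the plane spanned by $e_1,e_2$ has absolute value $\kappa(a)$. Let $\Phi_a:=\exp_a^{-1}$ be the corresponding normal coordinates. There is $r_0>0$, independent of $a$, such that on $B(a,r_0)$ the map $\Phi_a$ is $2\sqrt\mu$-bi-Lipschitz and $|D^2\Phi_a|\le1/r_0$.

Write $\mathcal R_a(x,x'):=\mathrm{Rm}_a(x,x',x',x)$, where $\mathrm{Rm}_a$ is the curvature tensor in the chosen frame. We have $|\mathcal R_a(e_1,e_2)|=\kappa(a)$ and $|\mathrm{Rm}_a|\le C(n)\kappa(a)$. In normal coordinates the metric has the Taylor expansion
\[
\hat g_a(y)\,\xi\cdot\xi=|\xi|^2-\tfrac13\mathcal R_a(y,\xi)+O(|y|^3|\xi|^2).
\]
We need two consequences. First, the flat metric $g_a:=D\Phi_a^TD\Phi_a$ satisfies
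\begin{equation}\label{flatapprox}
|g-g_a|+\ell\,|D(g-g_a)|\le C\kappa(a)\ell^2+O(\ell^3)\qquad\text{on }B(a,\ell),\quad\ell\le r_0.
\end{equation}
If $g$ is flat on a small geodesic ball centred at $a$, then $g_a=g$ there. Second, for small $\ell$ let $\varrho_{a,\ell}$ be the length distance of the metric $\hat g_a(\ell\,\cdot)$ on $B_2$. Then
\begin{equation}\label{distexp}
\varrho_{a,\ell}(x,x')^2=|x-x'|^2-\frac{\ell^2}{3}\mathcal R_a(x,x')+O(\ell^3)\qquad\text{for }x,x'\in B_1.
\end{equation}
Indeed, the minimizing geodesic is $O(\ell^2)$-close in $C^1$ to the segment $[x,x']$. The two curves thus have the same energy up to $O(\ell^4)$, and the energy of the segment is the right hand side of \eqref{distexp}.

\subsection{The Voronoi folding in an open set}
The following construction is our building block. Its constants do not depend on $\delta$.

\begin{lem}\label{lem:block}
Let $U\subset\R^n$ be bounded and open, $0<\delta\le1$, $M\ge1$, and let $w$ be an affine map with
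\[
\delta I\le I-Dw^TDw\le M\delta I .
\]
There exist $\tilde w\in w+\Lip_0(U)$, a locally finite family of disjoint open convex sets $P\subset U$ covering $U$ up to a null set, and numbers $r_P$ with $\diam P\le r_P\le\inf_Pd_U$, such that $\tilde w$ is a rigid motion on each $P$ and
\[
\int_P|D\tilde w-Dw|\,dx\le C\delta r_P^n,\qquad\sum_Pr_P^{n-\gamma}\le CJ_\gamma(U)\quad(0\le\gamma<1).
\]
Here $C$ depends only on $n$ and $M$.
\end{lem}

\begin{proof}
By the polar decomposition we may assume $w(x)=Sx$ with $S$ symmetric and $0\le S<I$. Put $H:=(I-S)(I+S)^{-1}$, so that
\[
S=(I-H)(I+H)^{-1},\qquad\tfrac\delta4I\le H\le\min\{1,M\delta\}I .
\]
The norm $\|y\|:=(Hy\cdot y/\delta)^{1/2}$ satisfies $\frac12|y|\le\|y\|\le\sqrt M|y|$.

Let $V:=(I+H)^{-1}U$ and $\beta:=1/100$, and choose $\eta$ with $2\sqrt M\eta=\beta$. Let $N$ be the closed set formed by $\R^n\setminus V$ and by the centres of the $(\eta,\infty)$-cubes of $V$. Denote by $N(y)$ the set of points of $N$ nearest to $y$ for the norm $\|\cdot\|$. Comparing with the centre of a cube whose closure contains $y$, we get
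\begin{equation}\label{nearest}
|y-a|\le\beta d_V(y)\qquad\text{for }y\in V,\ a\in N(y).
\end{equation}
Consider the convex function
\[
\psi(y):=\max_{a\in N}\big(Ha\cdot y-\tfrac12Ha\cdot a\big)=\tfrac12Hy\cdot y-\tfrac\delta2\min_{a\in N}\|y-a\|^2 .
\]
If $y\notin V$, then $\psi$ touches $\frac12Hy\cdot y$ from below at $y$, so $\partial\psi(y)=\{Hy\}$. Near a point $y\in V$, by \eqref{nearest}, $\psi$ is a maximum of finitely many affine functions, so $\partial\psi(y)=H\conv N(y)$.

Every $x\in\R^n$ can be written uniquely as $x=y+q$ with $q\in\partial\psi(y)$: the point $y$ is the minimizer of $\psi+\frac12|\cdot-x|^2$. Define
\[
\tilde w(x):=y-q .
\]
For two such decompositions we have
\begin{equation}\label{cayley}
|x-x'|^2-|\tilde w(x)-\tilde w(x')|^2=4(y-y')\cdot(q-q').
\end{equation}
The right hand side is nonnegative, so $\tilde w$ is $1$-Lipschitz. The points $y\notin V$ correspond exactly to the points $x=(I+H)y\notin U$, and there $\tilde w(x)=(I-H)y=Sx$. Thus $\tilde w\in w+\Lip_0(U)$.

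For each of the countably many sets $Z$ of the form $N(y)$, $y\in V$, let
\[
W_Z:=\{y:N(y)=Z\}\subset V,\qquad P_Z:=W_Z+H\conv Z .
\]
The set $W_Z$ is an intersection of hyperplanes and half-spaces. Hence the sets $P_Z$ are convex, and they form a partition of $U$. If $y,y'\in W_Z$ and $a,a'\in Z$, then $(y-y')\cdot H(a-a')=0$. By \eqref{cayley}, $\tilde w$ preserves distances on $P_Z$, so it is a rigid motion there. Our family consists of the nonempty interiors $P$ of the sets $P_Z$.

Choose $a_Z\in Z$ and put $\rho:=d_V(a_Z)$. By \eqref{nearest}, $W_Z$ and $Z$ lie within distance $2\beta\rho$ and $4\beta\rho$ of $a_Z$, respectively. Thus $P_Z$ lies within distance $6\beta\rho$ of $(I+H)a_Z$, a point where $d_U\ge\rho$. So we can take $r_P:=12\beta\rho$. The number of centres within distance $4\beta\rho$ of $a_Z$ is at most $C$, and therefore each centre serves as $a_Z$ for at most $C$ sets $Z$. This proves local finiteness and, by \eqref{whitneysum}, the bound $\sum r_P^{n-\gamma}\le CJ_\gamma(V)\le CJ_\gamma(U)$.

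If $Z$ is a single point, then $D\tilde w=I$ on $P$, and $|I-S|\le M\delta$. Otherwise $W_Z$ lies in a hyperplane and $\diam(H\conv Z)\le M\delta r_P$, so $|P|\le C\delta r_P^n$. In both cases the integral estimate follows.
\end{proof}

\begin{rem}
Taking $w=0$, we obtain in every bounded open set a solution of $Du\in O(n)$ with zero boundary values whose creases accumulate only at the boundary. The existence of such solutions in general domains is discussed in the introduction of \cite{CP}. We do not impose their further restriction of $Du$ to eight matrices.
\end{rem}

\section{Fine properties of isometric maps}\label{sec:fine}

In this section $\hat g\le4I$ is a smooth metric on $\overline B_2$ and $\varrho$ is its length distance in $B_2$. We consider a $\hat g$-isometry $v:\overline B_2\to\R^n$ such that
\begin{equation}\label{close}
|v(x)-x|\le\eps\quad\text{on }\overline B_2,\qquad0<\eps<\tfrac1{10}.
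\end{equation}
Let $E$ be the Borel set where $v$ is differentiable and $\det Dv<0$, and put $m(y):=\#(E\cap v^{-1}(y))$. The first lemma says that the length lost by $v$ is controlled by the reversed sheets lying over a segment.

\begin{lem}\label{lem:length}
For almost every $(y,y')\in B_1\times B_1$ with $m(y)=m(y')=0$, the points $y,y'$ have unique preimages $x,x'$, and
\[
|y-y'|\le\varrho(x,x')\le|y-y'|+2\int_{[y,y']}m\,d\Haus^1 .
\]
\end{lem}

\begin{proof}
The first inequality holds because $v$ does not increase the length of curves, as one sees by mollification.

By the area formula, for almost every $y$ the set $v^{-1}(y)$ is finite and consists of points where $v$ is differentiable and $Dv^TDv=\hat g$. For almost every $y\in B_1$, the sum of $\sigma_v$ over this set equals $\deg(v,B_2,y)$ (see \cite[Chapter 5]{FG}), which is $1$ by \eqref{close}. Hence
\[
\#v^{-1}(y)=1+2m(y)\qquad\text{for a.e. }y\in B_1 .
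\]
Fix $b\in B_2$, let $f:=\varrho(b,\cdot)$, and define
\[
\bar f(y):=\sum_{x\in v^{-1}(y)}\sigma_v(x)f(x).
\]
If $\xi\in C_c^\infty(B_1;\R^n)$, then $\xi\circ v$ has compact support in $B_2$. The Piola identity gives
\[
\dv\big(\det Dv\ Dv^{-1}(\xi\circ v)\big)=\det Dv\ (\dv\xi)\circ v
\]
in the sense of distributions. Using the area formula twice, we find
\begin{align*}
\int_{B_1}\bar f\,\dv\xi\,dy&=\int_{B_2}f\,\det Dv\ (\dv\xi)\circ v\,dx=-\int_{B_2}\det Dv\ (Dv^{-T}\nabla f)\cdot(\xi\circ v)\,dx\\
&=-\int_{B_1}\xi(y)\cdot\sum_{x\in v^{-1}(y)}\sigma_v(x)\,Dv(x)^{-T}\nabla f(x)\,dy .
\end{align*}
Now $|Dv^{-T}\nabla f|^2=\hat g^{-1}\nabla f\cdot\nabla f\le1$ a.e. Therefore $\bar f\in W^{1,1}(B_1)$ and $|\nabla\bar f|\le1+2m$. It follows that, for almost every pair $(y,y')$,
\[
|\bar f(y)-\bar f(y')|\le|y-y'|+2\int_{[y,y']}m\,d\Haus^1 .
\]
If $m(y)=m(y')=0$, the left hand side equals $|\varrho(b,x)-\varrho(b,x')|$. We conclude by letting $b$ range over a countable dense set.
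\end{proof}

We shall test $v$ near the $n+2$ points
\[
p_0:=0,\qquad p_i:=\tfrac12e_i\quad(1\le i\le n),\qquad p_{n+1}:=\tfrac12(e_1+e_2).
\]
In the next lemma the thick part $E_2$ of $E$ does not enter the final estimate at all.

\begin{lem}\label{lem:config}
There are $\eta_0,C_0>0$, depending only on $n$ and $\eps$, with the following property. Suppose that $E=E_1\cup E_2$ with $E_1,E_2$ Borel sets and $|E_1|+\Haus^{n-1}_\infty(E_2)\le\eta_0$. Then there are points $y_i\in B(p_i,\eps)$ and $x_i\in B(p_i,2\eps)$, $0\le i\le n+1$, such that
\[
\big|\varrho(x_i,x_j)-|y_i-y_j|\big|\le C_0|E_1|\qquad\text{for all }i,j .
\]
\end{lem}

\begin{proof}
Let $m_1(y):=\#(E_1\cap v^{-1}(y))$. Since $v$ is $2$-Lipschitz, we have $\int m_1\le2^n|E_1|$ and $\Haus^{n-1}_\infty(v(E_2))\le2^{n-1}\eta_0$. Choose the points $y_i$ independently and uniformly in the balls $B(p_i,\eps)\subset B_1$.

By \eqref{seg1}, the probability that some segment $[y_i,y_j]$ meets $v(E_2)$, or that $m_1(y_i)\ge1$ for some $i$, is at most $C(n,\eps)\eta_0$. This is less than $1/3$ for small $\eta_0$. By \eqref{seg2} and Markov's inequality, if $C_0$ is large, then with probability at least $2/3$
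\[
2\sum_{i<j}\int_{[y_i,y_j]}m_1\,d\Haus^1\le C_0|E_1| .
\]
So, with positive probability, this bound holds, $m=m_1$ on all the segments, and $m(y_i)=0$ for all $i$. We apply Lemma \ref{lem:length} with $x_i:=v^{-1}(y_i)$, which lies in $B(p_i,2\eps)$ by \eqref{close}.
\end{proof}

Curvature prevents the distances between $n+2$ points from being Euclidean in $\R^n$.

\begin{lem}\label{lem:curv}
There are $\eps\in(0,\frac1{10})$ and $c_0\in(0,1)$, depending only on $n$, with the following property. For every $\kappa_0>0$ there is $\ell_1>0$ such that, if $a\in\overline\Omega$, $\kappa(a)\ge\kappa_0$, $\ell\le\ell_1$ and $x_i,y_i\in B(p_i,2\eps)$, then
\[
\Delta:=\max_{i,j}\big|\varrho_{a,\ell}(x_i,x_j)-|y_i-y_j|\big|\ge c_0\kappa(a)\ell^2 .
\]
\end{lem}

\begin{proof}
We may assume $\Delta\le\kappa(a)\ell^2$. By \eqref{distexp},
\begin{equation}\label{yx}
|y_i-y_j|^2=|x_i-x_j|^2-\frac{\ell^2}3\mathcal R_a(x_i,x_j)+\Delta_{ij},\qquad|\Delta_{ij}|\le C(n)\Delta+O(\ell^3).
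\end{equation}
For small $\eps$ there are unique numbers $\alpha_0,\dots,\alpha_{n+1}$ with
\[
\sum_i\alpha_i=0,\qquad\sum_i\alpha_ix_i=0,\qquad\alpha_{n+1}=1 .
\]
When $x_i=p_i$, the nonzero ones are $\alpha_0=\alpha_{n+1}=1$ and $\alpha_1=\alpha_2=-1$. In that case
\[
\sum_{i,j}\alpha_i\alpha_j\mathcal R_a(p_i,p_j)=\tfrac2{16}(1-1-1)\mathcal R_a(e_1,e_2)=-\tfrac18\mathcal R_a(e_1,e_2).
\]
Since $|\mathrm{Rm}_a|\le C(n)\kappa(a)$, we can fix $\eps=\eps(n)$ so small that, for all admissible points, $|\alpha_i|\le2$, the vectors $y_j-y_0$ $(1\le j\le n)$ form a uniformly nondegenerate basis, and
\begin{equation}\label{stress}
\Big|\sum_{i,j}\alpha_i\alpha_j\mathcal R_a(x_i,x_j)\Big|\ge\frac{\kappa(a)}{16}.
\end{equation}
Let $Y:=\sum_i\alpha_iy_i$. Polarizing \eqref{yx} gives
\[
(y_i-y_0)\cdot(y_j-y_0)=(x_i-x_0)\cdot(x_j-x_0)+O(\ell^2).
\]
Multiplying by $\alpha_i$ and summing over $i$, we get $Y\cdot(y_j-y_0)=O(\ell^2)$ for all $j$, whence $|Y|=O(\ell^2)$. Therefore
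\[
\sum_{i,j}\alpha_i\alpha_j|y_i-y_j|^2=-2|Y|^2=O(\ell^4),\qquad\sum_{i,j}\alpha_i\alpha_j|x_i-x_j|^2=0 .
\]
Together with \eqref{yx} and \eqref{stress}, this yields $\kappa(a)\ell^2/48\le C(n)\Delta+O(\ell^3)$. The last term is absorbed when $\ell$ is small in terms of $\kappa_0$.
\end{proof}

\section{Exploiting a bound on the oscillation}\label{sec:lower}

Here $\Omega$ is any bounded open set, and no boundary condition is imposed. Put $L:=6\sqrt\mu$. We first show that every ball of radius $L\ell$ contains as much oscillation as a pleat of thickness $\kappa\ell^3$ crossing it.

\begin{prop}\label{prop:local}
There is $\eta=\eta(n,\mu)>0$ with the following property. For every $\kappa_0>0$ there is $\ell_2>0$ such that, if
\[
\kappa(a)\ge\kappa_0,\qquad\ell\le\ell_2,\qquad B(a,2L\ell)\subset\Omega,\qquad0<h\le\kappa(a)\ell^3,
\]
then every $g$-isometry $u$ on $\Omega$ satisfies
\[
\int_{B(a,L\ell)}e_h\,dx\ge\eta\,h\,\ell^{n-1}.
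\]
\end{prop}

\begin{proof}
Fix $\eps$ and $c_0$ as in Lemma \ref{lem:curv}. We take $\ell_2$ so small that $\kappa(a)\ell^2\le1$; in particular $h\le\ell$. Suppose that the inequality fails, and write $B:=B(a,L\ell)$, $B':=B(a,L\ell/2)$, $\sigma:=\sigma_u$.

\medskip
\emph{Step 1: splitting the reversed phase.} By \eqref{moll},
\[
\int_B|\sigma_h-\sigma|\le C\eta h\ell^{n-1},\qquad\int_B|\nabla\sigma_h|\le C\eta\ell^{n-1}.
\]
Let $\bar\sigma$ be the mean of $\sigma_h$ on $B$. Poincar\'e's inequality gives $\int_B|\sigma-\bar\sigma|\le C\eta\ell^n$. Composing $u$ with a reflection if necessary, we may assume $\bar\sigma\ge0$. Then
\[
|B\cap\{\sigma=-1\}|\le C\eta\ell^n,\qquad\int_B|1-\sigma_h|\le C\eta\ell^n .
\]
Split $B'\cap\{\sigma=-1\}$ into the part $A_1$ where $\sigma_h>0$ and the part $A_2$ where $\sigma_h\le0$. On $A_1$ we have $|\sigma_h-\sigma|\ge1$. On $A_2$ we have $\zeta(1-\sigma_h)\ge1$, where $\zeta\in C_c^\infty(B)$ is a cut-off function equal to $1$ on $B'$ with $|\nabla\zeta|\le C/\ell$. Using \eqref{boxing}, we obtain
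\[
|A_1|\le C\eta h\ell^{n-1},\qquad\Haus^{n-1}_\infty(A_2)\le C\eta\ell^{n-1}.
\]

\medskip
\emph{Step 2: rescaling.} The set $\Phi_a^{-1}(\ell\overline B_2)$ is contained in $B'$. The map $v(x):=\ell^{-1}u(\Phi_a^{-1}(\ell x))$ is an isometry on $\overline B_2$ for the metric $\hat g:=\hat g_a(\ell\,\cdot)=I+O(\ell^2)$. By Step 1, the set $E$ where it reverses the orientation satisfies $|E|\le C\eta$ and splits as $E_1\cup E_2$, with
\begin{equation}\label{split}
|E_1|\le C\eta\frac h\ell\le C\eta\,\kappa(a)\ell^2,\qquad\Haus^{n-1}_\infty(E_2)\le C\eta .
\end{equation}
Moreover $\int_{B_2}\operatorname{dist}^2(Dv,SO(n))\le C\eta+O(\ell^4)$. By \eqref{FJM} and Poincar\'e's inequality, after composing $v$ with an orientation preserving rigid motion,
\[
\int_{B_2}|v(x)-x|^2\,dx\le C\eta+O(\ell^4).
\]
Since $v$ is $2$-Lipschitz, this implies \eqref{close} if $\eta$ is small in terms of $n,\mu$ and $\ell_2$ is small.

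\medskip
\emph{Step 3: conclusion.} For small $\eta$, \eqref{split} allows us to apply Lemma \ref{lem:config}. It provides points $x_i,y_i$ with
\[
\max_{i,j}\big|\varrho_{a,\ell}(x_i,x_j)-|y_i-y_j|\big|\le C\eta\,\kappa(a)\ell^2 .
\]
This contradicts Lemma \ref{lem:curv} if $C\eta<c_0$ and $\ell_2\le\ell_1$.
\end{proof}

\begin{thm}\label{thm:lower}
There are $c=c(n,\mu)>0$ and $h_0=h_0(g,\Omega)>0$ such that every $g$-isometry $u:\Omega\to\R^n$ satisfies
\[
\omega(\sigma_u,h)\ge c\,\K\,h^{2/3}\quad\text{and}\quad\omega(Du,h)\ge c\,\K\,h^{2/3}\qquad\text{for all }0<h<h_0 .
\]
\end{thm}

\begin{proof}
We may assume $\K>0$. Since $\kappa$ is continuous, there are finitely many disjoint open cubes $Q_i\Subset\Omega$ with
\[
\kappa_i:=\inf_{Q_i}\kappa>0,\qquad\sum_i\kappa_i^{1/3}|Q_i|\ge\K/2 .
\]
Put $\lambda_i:=(h/\kappa_i)^{1/3}$. If $h$ is small, $Q_i$ contains at least $c|Q_i|\lambda_i^{-n}$ disjoint balls of radius $L\lambda_i$, and Proposition \ref{prop:local} applies to each of them with $\ell=\lambda_i$. By \eqref{moll},
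\[
\omega(\sigma_u,h)\ge\sum_i\int_{Q_i}e_h\,dx\ge c\sum_i|Q_i|\frac h{\lambda_i}=c\,h^{2/3}\sum_i\kappa_i^{1/3}|Q_i| .
\]
This proves the first inequality. The second follows from \eqref{sigmaDu}.
\end{proof}

\begin{cor}\label{cor:flat}
Let $0<s<1\le p<\infty$ with $sp\ge2/3$. If there is a $g$-isometry $u$ on $\Omega$ with $Du\in W^{s,p}(\Omega)$, or only with $\sigma_u\in W^{s,p}(\Omega)$, then $g$ is flat in $\Omega$.
\end{cor}

\begin{proof}
By \eqref{sigmaDu}, $\sigma_u\in W^{s,p}(\Omega)$ in both cases. Since $|\sigma_u(x)-\sigma_u(y)|\in\{0,2\}$, identity \eqref{gagliardo} gives
\begin{equation}\label{finite}
\int_0^\infty\omega(\sigma_u,h)\,\frac{dh}{h^{1+sp}}<\infty .
\end{equation}
By Theorem \ref{thm:lower}, this forces $\K=0$.
\end{proof}

\begin{rem}
In particular, the set $\{\det Du<0\}$ has infinite perimeter in every neighbourhood of a point where $\kappa>0$. If $\Sigma^u_\infty$ is defined, following \cite{CP}, as the set of points near which the phases do not form a Caccioppoli partition, then $\Sigma^u_\infty\supset\Omega\cap\{\kappa>0\}$ for every solution.
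\end{rem}

\section{Application to the Dirichlet problem}\label{sec:dirichlet}

We now show that the lower bound is attained. Recall the definition \eqref{threshold} of $\theta$.

\begin{thm}\label{thm:main}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded connected Lipschitz domain. Let $\varphi$ be strictly short and let $\eps>0$.
\begin{enumerate}
\item If $g$ is not flat in $\Omega$, there is $u\in\mathcal S$ with $\|u-\varphi\|_\infty<\eps$ such that
\[
\tau(\chi_\Omega Du,z)\le C(n,\mu)\,\K\,|z|^{2/3}\qquad\text{for all sufficiently small }z .
\]
\item If $g$ is flat in $\Omega$, there is $u\in\mathcal S$ with $\|u-\varphi\|_\infty<\eps$ such that
\[
\sup_{z\ne0}|z|^{-\gamma}\tau(\chi_\Omega Du,z)<\infty\qquad\text{for every }\gamma\in(0,1) .
\]
\item Let $0<s<1\le p<\infty$. If $sp<\theta$, the solution above satisfies $Du\in W^{s,p}(\Omega)$. If $sp\ge\theta$, no solution does.
\end{enumerate}
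\end{thm}

\begin{cor}\label{cor:selection}
Under the same assumptions, let $0<s<1$. The problem $\inf\{\mathcal F_s(u):u\in\mathcal S\}$ has a finite value if and only if $s<\theta$, and it then has a minimizer. If $g$ is not flat in $\Omega$, then for all $s<2/3$ sufficiently close to $2/3$,
\[
c(n,\mu)\,\frac{\K}{\frac23-s}\le\min_{\mathcal S}\mathcal F_s\le C(n,\mu)\,\frac{\K}{\frac23-s}.
\]
\end{cor}

The remainder of the section contains the proofs. We first treat a cube with a flat metric, then an open set with a given curvature bound, and finally the general case.

\subsection{Estimate for a cube with a flat metric}

\begin{prop}\label{prop:cube}
Let $Q$ be an open cube of diameter $r$, and let $0<\delta\le1$, $M\ge1$. Let $\Psi,v\in C^2(\overline Q;\R^n)$, where $\Psi$ is $M$-bi-Lipschitz and $r|D^2\Psi|\le M$. Put $g':=D\Psi^TD\Psi$ and $w:=v\circ\Psi^{-1}$, and assume that
\begin{equation}\label{cubehyp}
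\delta g'\le g'-Dv^TDv\le M\delta g',\qquad r|D^2w|\le M\delta .
\end{equation}
Then there are $\tilde v\in v+\Lip_0(Q)$ and an open set $G\subset Q$ of full measure such that, on each component of $G$, the map $\tilde v$ is the composition of $\Psi$ with a rigid motion. Moreover, for every $0\le\gamma<1$, the function $f:=D(\tilde v-v)$ satisfies
\[
J_\gamma(G)\le Cr^{n-\gamma},\qquad\|f\|_{L^1}\le C\delta r^n,\qquad\tau(f,z)\le C\delta^{1-\gamma}r^{n-\gamma}|z|^\gamma ,
\]
where $C$ depends only on $n$, $M$ and $\gamma$.
\end{prop}

\begin{proof}
On $U:=\Psi(Q)$ we have $\delta I\le I-Dw^TDw\le M\delta I$. Take the Whitney triangulation of $U$ with parameter $\eta$, and let $\bar w$ be the piecewise affine interpolant of $w$. Then $\bar w\in w+\Lip_0(U)$. Each simplex $T$ has diameter at most $\eta Mr$, so on $T$
\[
|D\bar w-Dw|\le C(n)\diam T\,\sup|D^2w|\le C(n)\eta M^2\delta\le\delta/8 ,
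\]
for a suitable $\eta=\eta(n,M)$. It follows that $\frac\delta2I\le I-D\bar w^TD\bar w\le2M\delta I$.

Apply Lemma \ref{lem:block} to $\bar w$ in the interior of each simplex. We obtain $\tilde w\in w+\Lip_0(U)$ and disjoint convex sets $P$, covering $U$ up to a null set, on which $\tilde w$ is a rigid motion. They satisfy $\diam P\le r_P\le Mr$ and $\int_P|D\tilde w-Dw|\le C\delta r_P^n$. By \eqref{Jconvex} and the properties of the triangulation,
\begin{equation}\label{sumP}
\sum_Pr_P^{n-\gamma}\le C\sum_T(\diam T)^{n-\gamma}\le CJ_\gamma(U)\le Cr^{n-\gamma}.
\end{equation}
Put $\tilde v:=\tilde w\circ\Psi$ and $G:=\bigcup_P\Psi^{-1}(P)$. The bound on $J_\gamma(G)$ follows from \eqref{Jconvex} and \eqref{sumP}.

Let $f_P:=f\chi_{\Psi^{-1}(P)}$, so that $\|f_P\|_{L^1}\le C\delta r_P^n$. On $\Psi^{-1}(P)$ we have $f=(R_P-Dw\circ\Psi)D\Psi$ with a constant matrix $R_P\in O(n)$. Hence $|f|\le C$ and $|Df|\le C/r\le C/r_P$ there. The boundary of $\Psi^{-1}(P)$ has $\Haus^{n-1}$-measure at most $Cr_P^{n-1}$. Thus $|Df_P|(\R^n)\le Cr_P^{n-1}$, and \eqref{tauBV} gives
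\[
\tau(f_P,z)\le C\min\{\delta r_P^n,\ |z|r_P^{n-1}\}\le C\delta^{1-\gamma}r_P^{n-\gamma}|z|^\gamma .
\]
We sum over $P$ using \eqref{sumP}, with $\gamma=0$ for the $L^1$ bound.
\end{proof}

\subsection{Estimate for sets with a given curvature bound}

\begin{prop}\label{prop:iteration}
Let $U\subset\Omega$ be a nonempty open set with $J_\gamma(U)<\infty$ for all $\gamma<1$. Let $\varphi$ be strictly short and let $\eps>0$.
\begin{enumerate}
\item If $\bar\kappa>0$ and $\kappa\le\bar\kappa$ on $U$, there are a $g$-isometry $u\in\varphi+\Lip_0(U)$ on $U$, with $\|u-\varphi\|_\infty<\eps$, and a constant $C'$ such that
\[
\tau(\chi_UDu,z)\le C(n,\mu)\,\bar\kappa^{1/3}|U|\,|z|^{2/3}+C'|z|^{3/4}\qquad\text{for all }z\in\R^n .
\]
\item If $\kappa=0$ on $U$, there is such an isometry with $\tau(\chi_UDu,z)\le C'_\gamma|z|^\gamma$ for all $z$ and all $\gamma\in(0,1)$.
\end{enumerate}
\end{prop}

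\begin{proof}
Constants with a prime may depend on all the data. Throughout, $\eta:=1/(2\mu)$.

\medskip
\emph{Step 1: smoothing the datum.} Let $\tilde d$ be a regularized distance for $U$ \cite[Chapter VI]{St}: it is smooth, $cd_U\le\tilde d\le d_U$, $|\nabla\tilde d|\le C$ and $|D^2\tilde d|\le C/d_U$. For small $t>0$ set
\[
\varphi_1(x):=\int_{B_1}\varphi\big(x+t\tilde d(x)y\big)\phi(y)\,dy .
\]
This map is smooth in $U$, with $|\varphi_1-\varphi|\le Ctd_U$ and $|D^2\varphi_1|\le C'/d_U$. Its gradient is the average of $D\varphi(x+t\tilde dy)(I+ty\otimes\nabla\tilde d)$ against $\phi(y)$. Since $g$ is uniformly continuous on $\overline\Omega$, we can fix $t$ so that $\varphi_1\in\varphi+\Lip_0(U)$, $\|\varphi_1-\varphi\|_\infty<\eps/2$ and $D\varphi_1^TD\varphi_1\le\lambda_1g$ for some $\lambda_1<1$.

\medskip
\emph{Step 2: the approximating metrics.} Until the end of Step 5 we consider case (1). Let
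\[
\ell_k:=\Lambda^{-k}\ell_0,\qquad\delta_k:=A\bar\kappa\ell_k^2,\qquad\Psi_{a,k}:=\sqrt{1-\delta_k}\,\Phi_a ,
\]
where $\Lambda\ge4$ is fixed in Step 5, and $\ell_0<r_0$ is small enough that $\delta_0\le\frac14$. The metric $g':=D\Psi_{a,k}^TD\Psi_{a,k}$ satisfies $g-g'=\delta_kg+(1-\delta_k)(g-g_a)$. By \eqref{flatapprox} we can choose $A=A(n,\mu)$, and then $\ell_0$ small, so that for all $a\in U$ and $k\ge0$,
\begin{equation}\label{state}
\tfrac12\delta_kg\le g-g'\le\tfrac32\delta_kg,\qquad|D(g-g')|\le\delta_k/\ell_k
\end{equation}
on $B(a,\ell_k)$.

We construct maps $u_k\in\varphi+\Lip_0(U)$ and open sets $G_k\subset U$ of full measure such that $u_k$ is smooth on $G_k$, and $g_k:=Du_k^TDu_k$ satisfies \eqref{state} on $G_k$ in place of $g'$.

\medskip
\emph{Step 3: the first map.} In each $(\eta,\ell_0)$-cube $Q$ of $U$, with centre $a$, we apply Proposition \ref{prop:cube} to $v=\varphi_1$ and $\Psi=\Psi_{a,0}$. If $\ell_0$ is small, then $D\varphi_1^TD\varphi_1\le\lambda_2g'$ with $\lambda_2:=(1+\lambda_1)/2$. Also $r_Q|D^2\varphi_1|\le C'$ on $Q$. So \eqref{cubehyp} holds with $\delta=1-\lambda_2$ and a constant $M$ which depends on the data but not on $Q$. This defines $u_0$ and $G_0$, and $|u_0-\varphi_1|\le C\ell_0$.

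By \eqref{tauBV} we have $\tau(\chi_QD\varphi_1,z)\le C'r_Q^{n-\gamma}|z|^\gamma$. Summing over the cubes with \eqref{whitneysum}, we find
\begin{equation}\label{first}
J_\gamma(G_0)<\infty,\qquad\tau(\chi_UDu_0,z)\le C'_\gamma|z|^\gamma\qquad\text{for every }\gamma\in(0,1) .
\end{equation}

\medskip
\emph{Step 4: the inductive step.} Let $Q$ be an $(\eta,\ell_{k+1})$-cube of $G_k$, with centre $a$. We take $v=u_k$ and $\Psi=\Psi_{a,k+1}$, and check the hypotheses of Proposition \ref{prop:cube}. The map $\Psi$ is $4\sqrt\mu$-bi-Lipschitz and $\ell_k|D^2\Psi|\le1$. We use \eqref{state} at level $k$ for $g_k$ and at level $k+1$ for $g'=D\Psi^TD\Psi$. Since $\delta_{k+1}\le\delta_k/16$ and $\frac12g\le g'\le g$, we get
\[
\tfrac14\delta_kg'\le g'-g_k\le3\delta_kg',\qquad|D(g'-g_k)|\le2\delta_k/\ell_k .
\]
For $w=u_k\circ\Psi^{-1}$, the matrix field
\[
b:=Dw^TDw=I-\big(D\Psi^{-T}(g'-g_k)D\Psi^{-1}\big)\circ\Psi^{-1}
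\]
therefore satisfies $b\ge\frac14I$ and $|Db|\le C\delta_k/\ell_k$. The identity
\[
2\,\partial_i\partial_jw\cdot\partial_lw=\partial_ib_{jl}+\partial_jb_{il}-\partial_lb_{ij}
\]
then gives $|D^2w|\le C\delta_k/\ell_k$. So \eqref{cubehyp} holds with $\delta=\delta_k/4$ and $M=M(n,\mu)$. In particular, $M$ is independent of $k$ and of $\Lambda$.

Apply Proposition \ref{prop:cube} in all these cubes. Let $u_{k+1}$ be the resulting map and $G_{k+1}$ the union of the resulting open sets. On $G_{k+1}\cap Q$ we have $g_{k+1}=g'$, so \eqref{state} holds at level $k+1$. Also $|u_{k+1}-u_k|\le C\ell_{k+1}$.

\medskip
\emph{Step 5: the estimates.} Fix $\gamma:=3/4$ and put $f_k:=D(u_{k+1}-u_k)$. Let $\Sigma_k$ be the sum of $r_Q^{n-\gamma}$ over the cubes of Step 4. Proposition \ref{prop:cube} and \eqref{whitneysum} give
\begin{gather}
\Sigma_k\le C\big(\ell_{k+1}^{-\gamma}|U|+J_\gamma(G_k)\big),\qquad J_\gamma(G_{k+1})\le C\Sigma_k,\label{rec}\\
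\|f_k\|_{L^1}\le C\delta_k|U|,\qquad\tau(f_k,z)\le C\delta_k^{1-\gamma}\Sigma_k|z|^\gamma,\label{incr}
\end{gather}
with $C$ independent of $\Lambda$. By \eqref{rec}, the numbers $j_k:=\ell_k^\gamma J_\gamma(G_k)$ satisfy
\[
j_{k+1}\le C_1\big(|U|+\Lambda^{-\gamma}j_k\big),\qquad C_1=C_1(n,\mu).
\]
We now fix $\Lambda=\Lambda(n,\mu)\ge4$ with $C_1\Lambda^{-\gamma}\le\frac12$. Since $j_0<\infty$, there is $k_0$ such that $j_k\le3C_1|U|$ for $k\ge k_0$. Hence $\Sigma_k\le C\ell_k^{-\gamma}|U|$ for these $k$.

The maps $u_k-\varphi$ are uniformly Lipschitz. They converge uniformly and, by \eqref{incr}, in $W^{1,1}$. By \eqref{state}, the limit $u\in\varphi+\Lip_0(U)$ of the $u_k$ is a $g$-isometry on $U$. It satisfies $\|u-\varphi\|_\infty\le\eps/2+C\ell_0<\eps$ if $\ell_0$ is small.

Let $t_k:=\delta_k\ell_k=A\bar\kappa\ell_k^3$, so that $\delta_k=(A\bar\kappa)^{1/3}t_k^{2/3}$. For $k\ge k_0$, \eqref{incr} gives
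\[
\tau(f_k,z)\le C\,\bar\kappa^{1/3}|U|\;t_k^{2/3}\min\Big\{1,\Big(\frac{|z|}{t_k}\Big)^{3/4}\Big\}.
\]
The sequence $t_k$ is geometric and $3/4>2/3$. Summing separately over $t_k\le|z|$ and $t_k>|z|$, we obtain
\[
\sum_{k\ge k_0}\tau(f_k,z)\le C\,\bar\kappa^{1/3}|U|\,|z|^{2/3}.
\]
By \eqref{first} and \eqref{incr}, the term $\chi_UDu_0$ and the finitely many $f_k$ with $k<k_0$ contribute at most $C'|z|^{3/4}$. This proves (1).

\medskip
\emph{Step 6: the flat case.} In case (2) we perform Steps 1 and 3 only, with $\Psi=\Phi_a$. By the choice of $\eta$, each cube lies in a small geodesic ball centred at $a$ and contained in $U$. Thus $g'=g$ on the cube, and $u_0$ is already a $g$-isometry. The estimate is \eqref{first}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and of its corollary}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assertion (2) is Proposition \ref{prop:iteration}(2) with $U=\Omega$.

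For (1), note that $\K>0$. Intersect $\Omega$ with the open cubes of a fine grid, obtaining finitely many sets $U_i$ with $J_\gamma(U_i)<\infty$ for all $\gamma<1$. Since $\kappa$ is uniformly continuous on $\overline\Omega$, we can choose the grid and numbers $\bar\kappa_i>\sup_{U_i}\kappa$ so that $\sum_i\bar\kappa_i^{1/3}|U_i|\le2\K$. Apply Proposition \ref{prop:iteration}(1) in each $U_i$. The resulting maps agree with $\varphi$ on the boundaries $\partial U_i$, so they define $u\in\mathcal S$. We have
\[
\tau(\chi_\Omega Du,z)\le\sum_i\tau(\chi_{U_i}Du,z)\le C\K|z|^{2/3}+C'|z|^{3/4},
\]
and the last term is absorbed for small $z$.

We turn to (3). Since $Du$ is bounded, $|Du(x)-Du(y)|^p\le C(p,\mu)|Du(x)-Du(y)|$. So (1), (2) and \eqref{gagliardo} with $t=sp$ give $Du\in W^{s,p}(\Omega)$ when $sp<\theta$. If $g$ is not flat and $sp\ge2/3$, no such solution exists by Corollary \ref{cor:flat}.

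Finally, let $sp\ge1$ and suppose that $u\in\mathcal S$ has $Du\in W^{s,p}(\Omega)$. Then \eqref{finite} holds, and it implies $\liminf_{h\to0}\omega(\sigma_u,h)/h=0$. By \eqref{moll}, $\nabla\sigma_h\to0$ in $L^1_{loc}(\Omega)$ along a sequence, so $\sigma_u$ is constant. The determinant is a null Lagrangian, and therefore
\[
\int_\Omega\sqrt{\det g}=\Big|\int_\Omega\det Du\Big|=\Big|\int_\Omega\det D\varphi\Big|\le\lambda^{n/2}\int_\Omega\sqrt{\det g}.
\]
This is impossible because $\lambda<1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:selection}]
The condition for finiteness is Theorem \ref{thm:main}(3) with $p=1$. A minimizing sequence is uniformly Lipschitz, and its gradients are bounded in $W^{s,1}(\Omega)$, hence precompact in $L^1(\Omega)$. A subsequence converges uniformly, and its gradients converge almost everywhere. The limit belongs to $\mathcal S$, and it is a minimizer by Fatou's lemma.

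Suppose that $g$ is not flat and $s<2/3$. By \eqref{gagliardo} and Theorem \ref{thm:lower}, every $u\in\mathcal S$ satisfies
\[
\mathcal F_s(u)\ge c\,\K\,\frac{h_0^{2/3-s}}{\frac23-s},
\]
with $h_0$ independent of $u$. The solution of Theorem \ref{thm:main}(1) satisfies $\mathcal F_s(u)\le C\K/(\frac23-s)+C'$, with $C'$ independent of $s\in[\frac12,\frac23)$. Both bounds follow by letting $s\uparrow2/3$.
\end{proof}

\begin{rem}
The estimates in Theorem \ref{thm:main} concern the extension of $Du$ by zero. The theorem can thus be applied in each simplex of a fine smooth triangulation of a closed Riemannian $n$-manifold. Every strictly short map of such a manifold into $\R^n$ is then a uniform limit of almost everywhere isometries whose differential lies in $B^{2/3}_{1,\infty}$, and hence in $B^{1/3}_{2,\infty}$. For instance, the round sphere can be folded into the plane with a differential in $H^s$ for every $s<1/3$. By Corollary \ref{cor:flat}, no open piece of it can be folded with a differential in $H^{1/3}$.
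\end{rem}

\end{document}
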